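\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\epsilon}
\newcommand{\ta}{\theta}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\title{Structure and Sensitivity in Private Risk Minimization:\\ A Majorizing Measure Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mechanisms for empirical risk minimization under differential privacy (DP) are calibrated to a set containing the gradients of the loss or, more generally, to a metric $\rho$ in which the loss of each record is $1$-Lipschitz. We determine the smallest excess risk that any mechanism can guarantee from this information. For every compact $\Theta\subset\RR^m$, every norm, $\ep\le1$ and $\ep n\ge\max\{2,m^2\}$, it equals
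\[
\gamma_2(\Theta,\sqrt\rho)^2/(\ep n)
\]
up to universal constants, where $\gamma_2$ is Talagrand's majorizing measure functional. The answer is the same under $\ep$-DP and under $(\ep,\delta)$-DP with $\delta\le1/(18n)$, and it is attained by a chain of exponential mechanisms. For smaller $n$ and for arbitrary compact metric spaces, a truncated form of the formula is correct within a factor of order $(\log\log\ep n)^2$. The minimax population risk has the additional term $\gamma_2(\Theta,\rho)/\sqrt n$. For convex losses under $\ep$-DP, we determine the minimax risk in every geometry within a factor of order $\log^2\min\{m,\ep n\}$, and we give a nearly optimal mechanism based on log-concave sampling.
\end{abstract}

\section{Introduction}

Differential privacy (DP), due to \citet{DMNS}, limits how much one record can affect the distribution of a released result. Many results of statistical interest are defined by minimizing a sum of losses over a parameter set $\Theta$. The basic tools for releasing them are the exponential mechanism \citep{MT} and objective perturbation \citep{CMS,KST}. Each needs a bound on the influence of a single record, and its accuracy depends on how that bound is expressed.

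\citet{AS} argued that this influence should be described by a set, the \emph{sensitivity space}. They proved that its convex hull generates the best of the $K$-norm mechanisms of \citet{HT} under several orderings. Applying the idea to the gradient of the loss, they improved objective perturbation for logistic regression, and they proposed tuning other mechanisms, such as that of \citet{RA}, in the same way. These comparisons take place inside a fixed family of mechanisms. The question behind them is what the best of \emph{all} mechanisms can do, given the sensitivity of the loss and the shape of $\Theta$.

Answers are known for particular geometries. For convex losses on the Euclidean ball, \citet{BST} showed that the $\ep$-DP rate is $m/(\ep n)$. \citet{TTZ} showed that the shape of $\Theta$ matters, through upper bounds in terms of Gaussian width under $(\ep,\delta)$-DP. That line of work on convex losses was continued for $\ell_p$ and general norms by \citet{AFKT}, \citet{BGN} and \citet{GLLST}. Without convexity, the rate on the Euclidean ball is $m/(\ep n)$ up to logarithmic factors, even under $(\ep,\delta)$-DP \citep{GTU,GLOT}; the lower bound embeds a selection problem \citep{BU,SU}. For a general parameter set, the standard upper bound runs the exponential mechanism on a net, and the standard lower bound uses one packing. We will see that neither has the right order in general. To our knowledge, no formula for the optimal risk in an arbitrary geometry has been given before.

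{\bf Our Contributions }
We give such a formula. Let $\rho$ be a metric in which the losses are $1$-Lipschitz. The optimal excess risk is governed by the square of Talagrand's functional $\gamma_2$, evaluated at the square root of $\rho$ (Theorem \ref{thm:main} and Corollary \ref{cor:main}). The constants do not depend on the dimension, the norm or the parameter set. When $\rho$ is the $\ell_1$ or $\ell_2$ distance, the formula says that the risk is the squared expected maximum of Brownian motion indexed by $\Theta$, divided by $\ep n$. We also obtain the minimax population risk (Theorem \ref{thm:pop}), and the $\ep$-DP risk for convex losses in every geometry up to a squared logarithm (Theorem \ref{thm:convex}).

The upper bound descends a tree of partitions, spending a share of the privacy-loss budget that depends on the path taken. Related multiscale ideas appear in private mean estimation \citep{BBNS}, in iterated exponential mechanisms for strongly convex losses \citep{GTU} and for isotonic regression \citep{GKKM}, and in non-private learning \citep{CGGG,AA}.

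The main work is the lower bound, which shows that no mechanism can avoid dividing its budget among the scales. It is a fingerprinting argument in the sense of \citet{BUV}, run with a prior whose records are negatively correlated, on the trees of \citet{Tal87,Tal21}. Privacy costs were also accumulated along a tree in the recent lower bounds for continual counting of \citet{BDL} and \citet{HL}. There the tree is fixed by the problem, whereas ours is extracted from an arbitrary metric space.

{\bf Organization } Section \ref{s:background} sets up the problem and gives a first example. Section \ref{s:main} contains the main results, and Section \ref{s:convex} treats convex losses. Section \ref{s:discussion} discusses what remains open. Proofs are collected in the appendix.

\section{Differential Privacy and the Sensitivity Metric}\label{s:background}

Two databases in $\mathcal X^n$ are \emph{adjacent} if they differ in one record.

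\begin{defn}[\citealp{DMNS,DKMMN}]
A random map $\hat\ta:\mathcal X^n\to\Theta$ is $(\ep,\delta)$-DP if $\PP(\hat\ta(X)\in B)\le\ee^\ep\,\PP(\hat\ta(X')\in B)+\delta$ for all adjacent $X,X'$ and all measurable $B$. It is $\ep$-DP if this holds with $\delta=0$.
\end{defn}

By induction, databases differing in $g$ records satisfy the same inequality with parameters $(g\ep,\,g\ee^{g\ep}\delta)$. This is called \emph{group privacy}.

\begin{defn}[Sensitivity Metric]
A metric $\rho$ on $\Theta$ is a \emph{sensitivity metric} for a loss $\ell$ if $|\ell(\ta;x)-\ell(\ta';x)|\le\rho(\ta,\ta')$ for all $\ta,\ta'\in\Theta$ and $x\in\mathcal X$.
\end{defn}

If $\Theta\subset\RR^m$ is convex and the gradients of the loss lie in a norm ball $K$, then $\rho(\ta,\ta')=\sup_{u\in K}u^\top(\ta-\ta')$ is a sensitivity metric. \citet{AS} assume only that the differences $\nabla\ell(\ta;x)-\nabla\ell(\ta;x')$ lie in $K$. That case is covered by subtracting $\ell(\cdot\,;x_0)$ from every loss, for a fixed $x_0$, and treating the subtracted sum as a public regularizer. Theorem \ref{thm:upper} allows such a regularizer.

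From now on $(\Theta,\rho)$ is a compact metric space of diameter $D>0$, and a record is identified with its loss. Thus a database is a list $X=(\ell_1,\dots,\ell_n)$ of $1$-Lipschitz functions, with total loss $L_X=\sum_i\ell_i$.

\begin{defn}
The \emph{minimax excess empirical risk} is
\[
R(\ep,\delta)=\inf_{\hat\ta}\ \sup_X\ \frac1n\,\EE\Big[L_X(\hat\ta(X))-\min_\Theta L_X\Big],
\]
where the infimum is over $(\ep,\delta)$-DP mechanisms. The \emph{minimax excess population risk} $R^{\rm pop}(\ep,\delta)$ is defined in the same way, with records drawn independently from an arbitrary distribution $P$ and with $L_X/n$ replaced by $\EE_P\,\ell$.
\end{defn}

Throughout, $0<\ep\le1$, $\ep n\ge2$, $J=\lfloor\log_2\ep n\rfloor$ and $M_j=2^{2^j}$. The letters $c$ and $C$ denote positive universal constants, and $\asymp$ means equality up to such constants. The \emph{entropy number} $e_k$ is the smallest radius of $2^{k-1}$ closed balls that cover $\Theta$. We put $H(u)=\max_{1\le k\le u}k\,e_k$.

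\subsection{Exploring the Sensitivity Metric}

Changing one record changes $L_X$ by a function whose oscillation is at most $2D$. The exponential mechanism with base measure $\mu$ therefore samples from the density proportional to $\exp(-\ep L_X/(2D))$ with respect to $\mu$. This calibration sees only the diameter of $\Theta$, and no choice of $\mu$ can make up for that.

\begin{example}\label{ex:sparse}
Let $\Pi=\prod_{j\ge0}\{1,\dots,M_j\}$, where two sequences are at distance $2^{-j}$ if they first differ in coordinate $j$. Let $\Sigma\subset\Pi$ consist of the sequences with at most one coordinate different from $1$.

Take the least $j\ge2$ with $4^j\ge\ep n$. The space $\Sigma$ contains $M_j$ disjoint open balls of radius $2^{-j}$. One of them, centered at $t$ say, has $\mu$-measure at most $1/M_j$. Give every record the loss $\min\{\rho(\cdot,t),2^{-j}\}$. The exponential mechanism lands in that ball with probability at most $\exp(\ep n2^{-j-1})/M_j\le1/2$. So its risk on $\Sigma$ is at least $c(\ep n)^{-1/2}$, for every $\mu$. Example \ref{ex:return} shows that the optimal risk is of order $(\ep n)^{-1}$.
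\end{example}

\section{Comparing All Private Mechanisms}\label{s:main}

We first recall the functional that describes the optimal risk. We then bound the risk from above using partitions of $\Theta$, and from below using trees inside $\Theta$.

\subsection{The Chaining Functional}

\begin{defn}[Chaining Functional: after \citealp{Tal21}]
A sequence of Borel partitions $\cA_0=\{\Theta\},\cA_1,\dots$ is \emph{admissible} if each refines the previous one and $|\cA_j|\le M_j$. Write $A_j(\ta)$ for the cell of $\cA_j$ containing $\ta$. For $d=\rho$ or $d=\sqrt\rho$, let
\[
\gamma^{[b]}(d)=\inf_{(\cA_j)}\ \sup_{\ta\in\Theta}\ \sum_{j=0}^b2^{j/2}\diam_dA_j(\ta),
\qquad
\Gamma_b=\gamma^{[b]}(\sqrt\rho)^2 .
\]
The value at $b=\infty$ is Talagrand's functional $\gamma_2(\Theta,d)$.
\end{defn}

Requiring Borel cells costs nothing, since cells can be replaced by their closures and then made disjoint.

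\begin{lem}\label{lem:basic}
\begin{enumerate}
\item $\gamma^{[b]}(d)\le\gamma^{[b+1]}(d)\le3\gamma^{[b]}(d)$.
\item If $\Theta\subset\RR^m$ and $\rho$ comes from a norm, then $\gamma_2(\Theta,d)\le C\gamma^{[\lfloor\log_2m\rfloor]}(d)$.
\item $\sqrt{\Gamma_b}\le C\sum_{j\le b}\sqrt{2^je_{2^j}}$.
\end{enumerate}
\end{lem}

\subsection{The Chained Exponential Mechanism}

Inside a cell of diameter $\Delta_j$, the sensitivity of the loss is of order $\Delta_j$. Choosing among the subcells with budget $\ep_j$ therefore costs about $2^j\Delta_j/\ep_j$ in total loss. The best division of $\ep$ gives the total $(\sum_j\sqrt{2^j\Delta_j})^2/\ep$, which explains both the square root and the square in $\Gamma_b$. Algorithm \ref{alg:chain} makes this division along every path at once.

\begin{algorithm}
\caption{Chained Exponential Mechanism}\label{alg:chain}
INPUT: $X$, $\ep$, a public continuous function $r$, and an admissible sequence $(\cA_j)$.
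\begin{algorithmic}[1]
\STATE Set $L=r+L_X$, $A_0=\Theta$, and $G=\sup_\ta\sum_{j\le J}(2^j\diam_\rho A_j(\ta))^{1/2}$.
\FOR{$j=0,\dots,J-1$}
\STATE Set $\Delta_j=\diam_\rho A_j$ and $\ep_j=\ep\sqrt{2^j\Delta_j}/G$. If $\Delta_j=0$, set $A_{j+1}=A_j$.
\STATE Otherwise draw $A_{j+1}$ among the cells $A\in\cA_{j+1}$ contained in $A_j$, with probability proportional to $\exp\big(-\frac{\ep_j}{2\Delta_j}\inf_AL\big)$.
\ENDFOR
\end{algorithmic}
OUTPUT: a fixed minimizer $\hat\ta$ of $r$ over the closure of $A_J$.
\end{algorithm}

\begin{thm}[Chained Exponential Mechanism]\label{thm:upper}
Algorithm \ref{alg:chain} is $\ep$-DP, and $\EE L(\hat\ta)-\min L\le3G^2/\ep$. Hence $R(\ep,0)\le3\Gamma_J/(\ep n)$.
\end{thm}

\subsection{Packing Trees}

\begin{defn}[Packing Tree: after \citealp{Tal21}]
A \emph{packing tree} for a metric $d$ is a finite rooted tree whose leaves are points of $\Theta$. Each internal node $v$ has an integer \emph{level} $j_v\ge0$, a \emph{scale} $\tau_v>0$, and exactly $M_{j_v}$ children. We require that
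\begin{enumerate}
\item leaves below different children of $v$ are at distance at least $\tau_v$;
\item if an internal node $w$ is a child of $v$, then $j_w>j_v$ and $\tau_w\le\tau_v/2$.
\end{enumerate}
The \emph{size} of the tree is the minimum over root-to-leaf paths of $\sum_v2^{j_v/2}\tau_v$. Its \emph{depth} is the largest number of edges on such a path. A single point is a tree of size zero.
\end{defn}

A tree with levels at most $b$ has depth at most $b+1$ and at most $M_0\cdots M_b\le M_{b+1}$ leaves. The next lemma is a truncated form of Talagrand's partition theorem. We prove it in the appendix by his greedy scheme.

\begin{lem}[Large Trees: after \citealp{Tal21}]\label{lem:tree}
For every finite $b$, there is a packing tree for $d$ with levels at most $b$ and size at least $c\,\gamma^{[b]}(d)$.
\end{lem}

For even $N\ge2$, let $R_N^*$ be the minimax excess empirical risk with $N$ records under $(1,\frac1{2N})$-DP. All of our lower bounds for $(\ep,\delta)$-DP reduce to this case.

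\begin{prop}[Fingerprinting on a Tree]\label{prop:finger}
There is a universal integer $C_0$ with the following property. If a packing tree for $\sqrt\rho$ has size $\sigma$, depth $h$ and levels at most $b$, and if $N\ge2^{h+b+C_0}$, then $NR_N^*\ge c\,\sigma^2$.
\end{prop}

In the proof, each record places a sign on every edge of the tree, and the gain of a leaf is a weighted sum of the signs along its path. We make the signs on each edge negatively correlated across records. If the other records give a path a large gain, a further record is then exponentially unlikely to be positive along the whole path. Yet every path has many such records. A mechanism that finds a large gain therefore gives some records away. The likelihood ratios multiply along the path, and this is why all scales draw on one budget.

\subsection{The Optimal Risk}

\begin{thm}[Majorizing Measure Theorem for Private Risk Minimization]\label{thm:main}
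Let $(\Theta,\rho)$ be any compact metric space, let $0\le\delta\le1/(18n)$, and put
\[
\underline\Gamma=\max\Big\{\Gamma_{\lfloor J/2\rfloor},\ \frac{\Gamma_J}{\log^2(2J)},\ H(\ep n)\Big\}.
\]
Then
\[
\frac{c\,\underline\Gamma}{\ep n}\le R(\ep,\delta)\le R(\ep,0)\le\frac{3\,\Gamma_J}{\ep n}.
\]
\end{thm}

The second term of $\underline\Gamma$ shows that the two sides are always within a factor of order $\log^2(2J)$, that is, $(\log\log\ep n)^2$. The first term makes them agree up to a constant once $n$ is moderately large. The third does the same for every $n$ when the entropy numbers are regular, as in Corollary \ref{cor:lp}.

\begin{cor}[Optimal Risk]\label{cor:main}
Let $0\le\delta\le1/(18n)$. Suppose that $\Theta\subset\RR^m$, $\rho$ comes from a norm and $\ep n\ge m^2$, or that $\Theta$ is any finite metric space and $\ep n\ge(\log_2|\Theta|)^2$. Then
\[
R(\ep,\delta)\asymp\frac{\gamma_2(\Theta,\sqrt\rho)^2}{\ep n}.
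\]
If moreover a centered Gaussian process $(B_\ta)$ satisfies $\EE(B_\ta-B_{\ta'})^2=\rho(\ta,\ta')$, then $R(\ep,\delta)\asymp(\EE\sup_\ta B_\ta)^2/(\ep n)$.
\end{cor}

The finite case gives the optimal error of private selection for any prescribed metric of pairwise sensitivities. The Gaussian process exists for the Euclidean distance, where it is L\'evy's Brownian motion, and also for the $\ell_1$ distance.

\begin{example}
In the logistic regression of \citet{AS}, the gradients lie in $[-1,1]^m$, so $\rho$ is the $\ell_1$ distance. Let $B_1,\dots,B_m$ be independent two-sided Brownian motions. For every compact constraint set $\Theta$ and $\ep n\ge m^2$, the best risk that can be guaranteed from this sensitivity alone is of order
\[
\frac1{\ep n}\Big(\EE\sup_{\ta\in\Theta}\sum_{i=1}^mB_i(\ta_i)\Big)^2 .
\]
\end{example}

\begin{example}\label{ex:return}
Return to the space $\Sigma$ of Example \ref{ex:sparse}. Call $i$ the \emph{index} of a sequence if its coordinate $i$ differs from $1$. Put $\cA_1=\{\Sigma\}$. For $j\ge2$, let $\cA_j$ consist of the singletons of index at most $j-2$, one cell for each index $i$ with $j-1\le i<2^j$, and one cell for everything else. This sequence is admissible. For a point of index $i$,
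\[
\sum_{j\ge2}\big(2^j\diam_\rho A_j\big)^{1/2}\le\sum_{j\ge2}\big(2^j2^{-2^j}\big)^{1/2}+\sum_{j\le i+1}2^{(j-i)/2}\le C,
\]
and the first sum alone covers the constant sequence. Hence $R(\ep,\delta)\asymp1/(\ep n)$.
\end{example}

\subsection{Population Risk}

The sampling error is described by the same functional, evaluated at $\rho$ itself.

\begin{thm}[Population Risk]\label{thm:pop}
Let $0\le\delta\le1/(18n)$ and $b=\lfloor\log_2n\rfloor$. Then
\[
c\Big(\frac{\gamma^{[b]}(\rho)}{\sqrt n}+\frac{\underline\Gamma}{\ep n}\Big)\le R^{\rm pop}(\ep,\delta)\le C\Big(\frac{\gamma^{[b]}(\rho)}{\sqrt n}+\frac{\Gamma_J}{\ep n}\Big).
\]
In particular, under the assumptions of Corollary \ref{cor:main},
\[
R^{\rm pop}(\ep,\delta)\asymp\frac{\gamma_2(\Theta,\rho)}{\sqrt n}+\frac{\gamma_2(\Theta,\sqrt\rho)^2}{\ep n}.
\]
\end{thm}

\section{Convex Losses}\label{s:convex}

In this section $\Theta\subset\RR^m$ is a convex body and $\rho$ comes from a norm $\|\cdot\|$. Write $R^{\rm cvx}(\ep)$ for the minimax excess empirical risk under $\ep$-DP when the losses are also convex. The hard losses of Proposition \ref{prop:finger} are not convex. However, the packing argument of \citet{HT} and \citet{BST} needs only distance functions, and Theorem \ref{thm:upper} shows that it is nearly tight in every geometry.

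\begin{thm}[Convex Losses]\label{thm:convex}
\[
\frac{c\,H(\ep n)}{\ep n}\le R^{\rm cvx}(\ep)\le R(\ep,0)\le C\log^2\big(2\min\{m,\ep n\}\big)\,\frac{H(\ep n)}{\ep n}.
\]
\end{thm}

Thus, under $\ep$-DP, convexity never lowers the minimax risk by more than a squared logarithm.

\subsection{Regression with $\ell_p$ Constraints}

For the classical norms the logarithm disappears, except possibly for the single pair $(p,q)=(1,\infty)$.

\begin{cor}[$\ell_p$ Constraints]\label{cor:lp}
Let $\Theta$ be the unit $\ell_p$ ball and $\rho$ the $\ell_q$ distance, where $1\le p,q\le\infty$ and $\alpha=1/p-1/q<1$. Let $\delta\le1/(18n)$. Up to constants depending on $p$ and $q$, both $R(\ep,\delta)$ and $R^{\rm cvx}(\ep)$ equal
\[
\begin{cases}
m^{1-\alpha}/(\ep n)&\text{if }\ep n\ge m,\\[2pt]
\min\big\{1,\big(\log(2m/(\ep n))/(\ep n)\big)^{\alpha}\big\}&\text{if }\ep n<m,\ \alpha>0,\\[2pt]
m^{-\alpha}&\text{if }\ep n<m,\ \alpha\le0.
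\end{cases}
\]
\end{cor}

For example, take an $\ell_1$ constraint and covariates in the Euclidean unit ball, so that $\alpha=1/2$. In high dimension the rate is $(\log m/(\ep n))^{1/2}$, whereas the exponential mechanism on a net guarantees only $(\log m/(\ep n))^{1/3}$.

\subsection{Chaining by Log-Concave Sampling}

Algorithm \ref{alg:chain} enumerates partitions, which is impractical in high dimension. For convex losses, the partitions can be replaced by a Gaussian kernel. Let $Z\sim N(0,I_m)$, let $|\cdot|$ be the Euclidean norm, and let $\psi(y)=\sup_{\ta,\ta'\in\Theta}y^\top(\ta-\ta')$. For an invertible matrix $A$, put
\[
a_1=(\EE\|AZ\|^2)^{1/2},\qquad a_2=(\EE\,\psi(A^{-\top}Z)^2)^{1/2}.
\]

\begin{algorithm}
\caption{Chaining with a Gaussian Kernel}\label{alg:convex}
INPUT: convex losses $X$, $\ep$, and an invertible matrix $A$.
\begin{algorithmic}[1]
\STATE Set $T=\lceil\log_2\ep n\rceil$ and $\Theta_0=\Theta$.
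\FOR{$t=0,\dots,T-1$}
\STATE Set $r=2^{-t}D$, $\beta=\ep/(2Tr)$ and $\omega=r/(8a_1)$.
\STATE Draw $y$ from the density proportional to $\ee^{-\varphi(y)}$, where
\[
\varphi(y)=\inf\Big\{\beta L_X(\ta)+\frac{|A^{-1}(y-\ta)|^2}{2\omega^2}:\ \ta\in\Theta_t,\ \|y-\ta\|\le r/4\Big\}.
\]
\STATE Set $\Theta_{t+1}=\{\ta\in\Theta_t:\|y-\ta\|\le r/4\}$.
\ENDFOR
\end{algorithmic}
OUTPUT: a point of $\Theta_T$, chosen without further use of $X$.
\end{algorithm}

\begin{thm}[Log-Concave Mechanism]\label{thm:logconcave}
Algorithm \ref{alg:convex} is $\ep$-DP, draws only from log-concave densities, and has excess empirical risk at most $18T^2a_1a_2/(\ep n)$. Some matrix $A$, depending only on $\Theta$ and the norm, satisfies $a_1a_2\le C\log^4(2m)H(m)$.
\end{thm}

By Theorem \ref{thm:convex}, this mechanism is optimal up to logarithmic factors in every geometry once $\ep n\ge m$. It needs no smoothness and no bound on a Hessian. We treat log-concave sampling as an exact primitive, and we do not analyze the cost of finding $A$.

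\section{Discussion}\label{s:discussion}

The sensitivity of a loss and the shape of the parameter set affect private risk minimization through a single functional of the sensitivity metric. Our lower bounds are minimax over the losses that share this metric. A particular loss can be easier, and a mechanism must then use more than its sensitivity to benefit. Likewise, the equivalence of $\ep$-DP and $(\ep,\delta)$-DP concerns general Lipschitz losses. It fails for convex losses, already on the Euclidean ball \citep{BST}.

{\bf A cautionary example } Entropy numbers are easier to compute than $\Gamma_J$, but they do not determine the risk. The spaces $\Pi$ and $\Sigma$ of Example \ref{ex:sparse} both have $e_k\asymp1/k$, and the risk on $\Sigma$ is of order $1/(\ep n)$. On $\Pi$, a set of diameter less than $2^{-j-1}$ has uniform measure at most $1/M_{j+1}$. So at least half of the uniform measure lies in cells of $\cA_j$ of diameter at least $2^{-j-1}$. Averaging over $\ta$ gives $\Gamma_b\ge(b+1)^2/8$. With Lemma \ref{lem:basic} and Theorem \ref{thm:main}, the risk on $\Pi$ is of order $\log^2(\ep n)/(\ep n)$, for every $n$. The packing bound $H(\ep n)/(\ep n)$ misses this by the full squared logarithm.

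{\bf Future work } Two gaps remain. For small $n$ and irregular spaces, we do not know whether the factor $\log^2(2J)$ in Theorem \ref{thm:main} is needed. For convex losses, we do not know the risk up to a universal constant.

\section{Appendix}

\subsection{Technical Lemmas}

\begin{lem}[Two Points]\label{lem:two}
$NR_N^*\ge D/10$.
\end{lem}
\begin{proof}
Let $f=\rho(\cdot,\ta_0)$, where $\ta_0$ is an endpoint of a diameter, so that $\min f=0$ and $\max f=D$. Let $p$ and $p'$ be the probabilities that $f(\hat\ta)\le D/2$ on the databases $(f,0,\dots,0)$ and $(-f,0,\dots,0)$. The expected excess total losses are at least $(1-p)D/2$ and $p'D/2$. Privacy gives $p\le\ee p'+1/4$, so $\max\{1-p,p'\}\ge3/(4+4\ee)>1/5$.
\end{proof}

The second half of the next lemma uses the resampling reduction of \citet{BFTT}.

\begin{lem}[Reduction to $\ep=1$]\label{lem:reduce}
Let $\delta\le1/(18n)$. Then $R(\ep,\delta)\ge R_N^*/2$ for some even $N\in[\ep n/2,2\ep n]$, and $R^{\rm pop}(\ep,\delta)\ge R_N^*$ for some even $N\in[3\ep n,4\ep n]$.
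\end{lem}
\begin{proof}
Let $g=\lfloor1/\ep\rfloor$ and let $N$ be the largest even integer at most $n/g$. Given $N$ records, repeat each $g$ times, pad with zero losses, and run an $(\ep,\delta)$-DP mechanism. The result is $(1,g\ee\delta)$-DP, and $g\ee\delta\le1/(2N)$. Since $gN\ge n/2$, the first claim follows.

For the second, let $N$ be the least even integer at least $3\ep n$. Given $N$ records, run the mechanism on $n$ draws from them with replacement. Its population risk is then the empirical risk on the $N$ records. To check privacy, fix a record $i$ and an event. Let $k\sim\mathrm{Bin}(n,1/N)$ count the draws of record $i$. Let $p_0$ be the probability of the event when these draws are replaced by fresh draws from the other records. It depends neither on $k$ nor on record $i$. By group privacy, the probability of the event given $k$ lies between $\ee^{-k\ep}p_0-k\delta$ and $\ee^{k\ep}(p_0+k\delta)$, whatever record $i$ is. We have
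\[
\EE\ee^{k\ep}\le\ee^{2/3},\qquad\EE\ee^{-k\ep}\ge\ee^{-1/3},\qquad\EE k\ee^{k\ep}\le\ee^{5/3}n/N .
\]
So the new mechanism is $(1,\delta')$-DP with $\delta'=(\ee+\ee^{5/3})\delta n/N\le1/(2N)$.
\end{proof}

We next turn signs on a tree into losses on $\Theta$. Take a packing tree for $\rho$ and put $s_v=\tau_v$, or one for $\sqrt\rho$ and put $s_v=\tau_v^2$. In both cases, leaves below different children of $v$ are at $\rho$-distance at least $s_v$, and $s_v$ at least halves from parent to child. For a non-root node $u$, write $u^-$ for its parent. For a leaf $t$, write $[t]$ for the set of non-root nodes on its path. Let $\pi$ send each point of $\Theta$ to a nearest leaf.

\begin{lem}[Embedding]\label{lem:embed}
Given signs $\xi_u\in\{\pm1\}$, put $w_\xi(t)=\sum_{u\in[t]}s_{u^-}\xi_u$ and
\[
\ell_\xi(\ta)=\min_{\text{leaves }t}\{\rho(\ta,t)-w_\xi(t)/8\}.
\]
Then $\ell_\xi$ is $1$-Lipschitz and $\ell_\xi(\ta)\ge-w_\xi(\pi(\ta))/8$, with equality at the leaves.
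\end{lem}
\begin{proof}
If the paths of $t$ and $t'$ split at $v$, then $|w_\xi(t)-w_\xi(t')|\le4s_v\le4\rho(t,t')$. Since $\rho(t,\pi(\ta))\le2\rho(\ta,t)$, it follows that $w_\xi(t)/8\le w_\xi(\pi(\ta))/8+\rho(\ta,t)$ for every leaf $t$. This is the inequality. At a leaf, take $t=\ta$ in the minimum.
\end{proof}

\subsection{Proofs for Section \ref{s:main}}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
For part 1, repeat the last partition.

For part 2, comparing volumes shows that a set of diameter $\Delta$ in an $m$-dimensional normed space splits into at most $17^m$ Borel sets of diameter at most $\Delta/4$. Put $b=\lfloor\log_2m\rfloor$. Then $M_j\ge17^m$ for $j\ge b+4$. Keep $\cA_b$ until level $b+4$, and from then on split every cell in this way. This is admissible because $M_j^2=M_{j+1}$, and the added terms decay geometrically.

For part 3, obtain $\cA_{j+1}$ by refining $\cA_j$ with a cover by at most $M_j$ balls of radius $e_{2^j}$. Also $D\le2e_1$.
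\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Changing one record changes $L$ by a function whose values on $A_j$ lie in an interval of length $2\Delta_j$. The changes in the scores $\inf_AL$ lie in the same interval. So the probability of each choice at step $j$ changes by a factor of at most $\ee^{\ep_j}$. Every possible sequence $A_0,\dots,A_J$ is the sequence of cells of some point. Hence $\sum_{j\le J}\sqrt{2^j\Delta_j}\le G$, where $\Delta_J=\diam_\rho A_J$, and so $\sum_{j<J}\ep_j\le\ep$. The output depends only on $A_J$, which proves privacy.

When one of $M$ options is drawn with weights $\exp(-\beta\cdot\text{score})$, the expected score exceeds the minimum by at most $(\log M)/\beta$. Therefore
\[
\EE\Big[\inf_{A_{j+1}}L-\inf_{A_j}L\ \Big|\ A_j\Big]\le\frac{2\Delta_j\log M_{j+1}}{\ep_j}\le\frac{3G}{\ep}\sqrt{2^j\Delta_j}.
\]
At the end, $L(\hat\ta)-\inf_{A_J}L\le n\Delta_J\le2^{J+1}\Delta_J/\ep\le2G\sqrt{2^J\Delta_J}/\ep$. Summing gives $3G^2/\ep$.
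\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tree}]
Distances and closed balls $B(x,r)$ refer to $d$. For nonempty $A\subset\Theta$, let $F_j(A)$ be the supremum of the sizes of packing trees with leaves in $A$ and levels in $[j,b]$. It increases with $A$ and decreases with $j$. Put $F=F_0(\Theta)<\infty$. The tree with two leaves shows that $F\ge\diam\Theta$.

Suppose that $j\le b$ and that $U_1,\dots,U_{M_j}\subset A$ are nonempty, have diameters at most $\tau/2$, and are at mutual distances at least $\tau$. Joining trees in these sets under a new root gives
\begin{equation}\label{eq:growth}
F_j(A)\ge2^{j/2}\tau+\min_iF_{j+1}(U_i).
\end{equation}

Fix $\eta>0$. We build $\cA_0,\dots,\cA_b$, giving each cell $A$ a label $r(A)\ge\diam A$, starting from $r(\Theta)=\diam\Theta$. To split $A\in\cA_j$ with label $r$, put $f(x)=F_{j+1}(A\cap B(x,r/256))$. Repeat the following step $M_j-1$ times, or until nothing is left of $A$. Choose a remaining point $x_i$ at which $f$ is within $\eta$ of its supremum over the remaining points. Remove the remaining points within distance $r/32$ of $x_i$, and make them a cell with label $r/16$. Whatever is left at the end forms one more cell, with label $r$. The resulting sequence is admissible.

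If $x$ lies in the leftover cell, apply \eqref{eq:growth} with $\tau=r/64$ to the sets $A\cap B(\cdot,r/256)$ centered at $x_1,\dots,x_{M_j-1}$ and $x$. This gives
\begin{equation}\label{eq:stall}
2^{j/2}r/64\le F_j(A)-F_{j+1}(A\cap B(x,r/256))+\eta .
\end{equation}

Fix $\ta$, and put $r_j=r(A_j(\ta))$ and $a_j=2^{j/2}r_j$. Call $j<b$ \emph{stalled} if $r_{j+1}=r_j$. Let $j_k$ be the last stalled index with $r_j=16^{-k}r_0$, when there is one. If $k'\ge k+2$, then $j_{k'}>j_k$ and $A_{j_{k'}}(\ta)\subset A_{j_k}(\ta)\cap B(\ta,r_{j_k}/256)$. So the inequalities \eqref{eq:stall} with $x=\ta$ telescope over even $k$, and also over odd $k$. Hence $\sum_ka_{j_k}\le128F+64b\eta$.

The stalled indices with a given label contribute a geometric series, so the sum of $a_j$ over all stalled $j$ is at most $4\sum_ka_{j_k}$. Finally, $a_{j+1}=\sqrt2\,a_j$ if $j$ is stalled, and $a_{j+1}=\sqrt2\,a_j/16$ otherwise. Thus
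\[
\sum_{j\le b}a_j\le a_0+4\sqrt2\,(128F+64b\eta)+\frac{\sqrt2}{16}\sum_{j\le b}a_j .
\]
Since $a_0\le F$, letting $\eta\to0$ gives $\gamma^{[b]}(d)\le CF$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finger}]
We may assume that all levels are at least a universal constant $j_0$, chosen in Step 1. Indeed, descending from the root to a leaf or to a node of level at least $j_0$ loses at most $C\sqrt D$ in size, and Lemma \ref{lem:two} absorbs this loss. Put $B=(\sigma/41)^2$. By the same lemma we may assume that $B\ge D$. Then $\kappa_u=s_{u^-}/B\le1$ for every non-root node $u$.

\emph{The prior.} Let $\xi=(\xi_{iu})$ be a random sign matrix, with rows $i=1,\dots,N$ and one column for each non-root node $u$. Put $S_u=\sum_i\xi_{iu}$. The columns are independent, and column $u$ has probability mass function proportional to $\exp(-\kappa_uS_u^2/2)$. Record $i$ is the loss that Lemma \ref{lem:embed} associates with row $i$. For a leaf $t$, put
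\[
W(t)=\sum_{u\in[t]}s_{u^-}S_u .
\]
Let $\hat\ta$ be any $(1,\frac1{2N})$-DP mechanism, and put $\hat t=\pi(\hat\ta)$. By Lemma \ref{lem:embed}, its excess total loss is at least $(\max_tW(t)-W(\hat t))/8$.

\emph{Step 1: $\PP(\max_tW(t)\ge8B)\ge3/4$.} Fix $u$, and write $p_k=\PP(S_u=2k)$ and $\lambda=2\kappa_u+4/N\le4$. For $0\le k\le N/4$,
\[
\frac{p_{k+1}}{p_k}=\frac{N/2-k}{N/2+k+1}\,\ee^{-2\kappa_u(2k+1)}\ge\ee^{-\lambda(2k+1)} .
\]
So for integers $0\le k<a\le N/8$ we have $p_{k+a}\ge\ee^{-3\lambda a^2}p_k$. Summing over $k$ and using $\PP(S_u\ge0)\ge1/2$ gives $\PP(S_u\ge2a)\ge\ee^{-3\lambda a^2}/4$.

Let $v=u^-$ have level $j$, and take $a=\lceil(2^j/(12\lambda))^{1/2}\rceil$. Then $a\le N/8$ when $C_0$ is large, and $3\lambda a^2\le2^{j-1}+24$. So the probability that none of the $M_j$ children of $v$ has $S_u\ge2a$ is at most $\exp(-M_j\ee^{-2^{j-1}-24}/4)$. Since $\log2>1/2$, we can choose $j_0$ so that these bounds sum to at most $1/4$ over $j\ge j_0$.

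Walk down from the root, always moving to such a child. The columns inspected at each step are independent of the earlier ones, and the levels increase. So with probability at least $3/4$ the walk reaches a leaf $t$. Because $\lambda\le6\max\{\kappa_u,1/N\}$, the step from $v$ adds to $W(t)$ at least
\[
2as_v\ge\tfrac15\min\Big\{\sqrt{B2^js_v},\ s_v\sqrt{2^jN}\Big\}\ge\tfrac15\Big(\sqrt{B2^js_v}-B\sqrt{2^j/N}\Big).
\]
The last inequality holds because the second term of the minimum is the smaller one only when $s_v<B/N$. For large $C_0$ we have $\sum_{j\le b}\sqrt{2^j/N}\le1$. Hence $W(t)\ge(\sigma\sqrt B-B)/5=8B$.

\emph{Step 2: every path has many positive rows.} Say that row $i$ is \emph{positive on $t$} if $\xi_{iu}=1$ for all $u\in[t]$. Put $h_t=|[t]|\le h$. Let $\mathcal G$ be the event that, for every leaf $t$, at least $N2^{-h_t}/2$ rows are positive on $t$.

Put $y=N2^{-h}$. With uniformly random signs, a given leaf fails with probability at most $\ee^{-y/8}$, by the Chernoff bound. The law of each of our columns has density at most $N+1$ with respect to the uniform law, because a uniform column has sum zero with probability at least $1/(N+1)$. Therefore
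\[
\PP(\mathcal G^c)\le2^{2^{b+1}}(N+1)^h\,\ee^{-y/8}.
\]
Here $y\ge2^{b+C_0}$ and $h\le b+1$, so $2^h\le y$ and $N\le y^2$. It follows that $\PP(\mathcal G^c)\le1/8$ when $C_0$ is large.

\emph{Step 3: $\PP(W(\hat t)\ge7B)\le1/4$.} Let $S_u^{-i}$ and $W^{-i}$ denote the sums without row $i$. Given the other rows, the entries of row $i$ are independent, and
\[
\PP(\xi_{iu}=1\mid\text{other rows})=\frac{\exp(-\kappa_uS_u^{-i})}{2\cosh(\kappa_uS_u^{-i})}\le\tfrac12\exp(-\kappa_uS_u^{-i}).
\]
So row $i$ is positive on $t$ with conditional probability at most $2^{-h_t}\exp(-W^{-i}(t)/B)$. Define
\[
g_i(t,\xi)=2^{h_t}\,\mathbf 1\{\text{row $i$ is positive on $t$}\}\,\mathbf 1\{W^{-i}(t)\ge5B\}.
\]
For each fixed $t$, its conditional mean given the other rows is at most $\ee^{-5}$.

Let $\hat t_i$ be the rounded output when record $i$ is replaced by the zero loss. It is independent of row $i$ given the other rows, so $\EE g_i(\hat t_i,\xi)\le\ee^{-5}$. For each fixed $\xi$, apply the privacy inequality to the function $g_i(\cdot,\xi)$, which takes values in $[0,2^h]$. Averaging over $\xi$ gives
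\[
\EE g_i(\hat t,\xi)\le\ee\,\EE g_i(\hat t_i,\xi)+\frac{2^h}{2N}\le\ee^{-4}+\frac{2^h}{2N}.
\]
One row contributes at most $2D\le2B$ to $W$. So if $W(\hat t)\ge7B$ and $\mathcal G$ holds, then $N^{-1}\sum_ig_i(\hat t,\xi)\ge1/2$. By Markov's inequality, this has probability at most $2\ee^{-4}+2^h/N\le1/8$. Together with Step 2, this proves the claim.

By Steps 1 and 3, the excess total loss is at least $B/8$ with probability at least $1/2$. Thus $NR_N^*\ge B/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is Theorem \ref{thm:upper}. By Lemma \ref{lem:reduce}, it remains to show that $NR_N^*\ge c\underline\Gamma$ for every even $N\in[\ep n/2,4\ep n]$. Put $I=\lfloor\log_2N\rfloor-C_0-1$, so that $|I-J|\le C$. If $I<0$, then $\underline\Gamma\le CD$ and Lemma \ref{lem:two} suffices. Otherwise, Proposition \ref{prop:finger} applies to every tree whose depth $h$ and largest level $b$ satisfy $h+b\le I+1$. We treat the three terms of $\underline\Gamma$ in turn, using part 1 of Lemma \ref{lem:basic} to pass between $I$ and $J$.

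\emph{First term.} Every tree with levels at most $\lfloor I/2\rfloor$ qualifies. Apply Lemma \ref{lem:tree}.

\emph{Second term.} By Lemma \ref{lem:tree}, take a tree with levels at most $I$ and size $\sigma\ge c\sqrt{\Gamma_I}$. Divide the levels into the block $\{I\}$ and the blocks $\{j:2^{k-1}\le I-j<2^k\}$ for $k\ge1$. There are $Q\le C\log(2J)$ nonempty blocks.

Starting from any internal node, keep descending as long as the level stays in the same block. Replace each node at which the descent stops by one leaf below it. The resulting \emph{piece} is a packing tree with $h+b\le I+1$. Some piece has size at least $\sigma/Q$. Otherwise, following a minimizing path through successive pieces, of which there are at most $Q$, would give a root-to-leaf path with sum less than $\sigma$. Apply Proposition \ref{prop:finger} to that piece.

\emph{Third term.} The case $k=1$ is Lemma \ref{lem:two}. Let $2\le k\le\ep n$ and $0<s<e_k$. A maximal $s$-separated set has more than $2^{k-1}$ points. It contains the leaves of a tree of depth one and level $j=\min\{I,\lfloor\log_2(k-1)\rfloor\}$, whose squared size is $2^js\ge cks$.
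\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In the first case $\lfloor J/2\rfloor\ge\lfloor\log_2m\rfloor$, so part 2 of Lemma \ref{lem:basic} gives $\Gamma_{\lfloor J/2\rfloor}\asymp\Gamma_\infty$. In the second case the same holds because the partition at level $\lfloor J/2\rfloor+1$ may consist of singletons. The last claim follows from the majorizing measure theorem \citep{Tal87,Tal21}. It states that a centered Gaussian process satisfies $\EE\sup_\ta B_\ta\asymp\gamma_2(\Theta,d)$, where $d(\ta,\ta')^2=\EE(B_\ta-B_{\ta'})^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pop}]
\emph{Upper bound.} Run Algorithm \ref{alg:chain}. Its excess population risk exceeds its excess empirical risk by at most $\EE\sup_{\ta,\ta'}(Y_\ta-Y_{\ta'})$, where $Y=\EE_P\,\ell-L_X/n$. We use the generic chaining bound \citep[Chapter 2]{Tal21}: if $\PP(|Y_\ta-Y_{\ta'}|\ge x)\le2\exp(-x^2/(2d(\ta,\ta')^2))$ for all $x>0$, then this expected supremum is at most $C\gamma_2$ for the metric $d$. By Hoeffding's inequality, the hypothesis holds with $d=\rho/\sqrt n$.

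Take a nearly optimal admissible sequence for $\gamma^{[b]}(\rho)$, and apply the bound to a set of representatives of the cells of $\cA_b$. Passing from $\ta$ to its representative changes $Y_\ta$ by at most $2\diam_\rho A_b(\ta)\le3\cdot2^{b/2}\diam_\rho A_b(\ta)/\sqrt n$. The total is at most $C\gamma^{[b]}(\rho)/\sqrt n$.

\emph{Lower bound.} The term $\underline\Gamma/(\ep n)$ follows from Lemma \ref{lem:reduce} and the proof of Theorem \ref{thm:main}. The other term holds without privacy. First, the risk is at least $cD/\sqrt n$. To see this, let the loss be a random sign times the function $f$ of Lemma \ref{lem:two}, where the sign has mean $\pm1/(4\sqrt n)$. The two laws of the sample are within total variation distance $1/2$.

Now take a packing tree for $\rho$ with levels at most $b$ and size $\sigma\ge c\gamma^{[b]}(\rho)$. Independently, \emph{mark} each child of each node of level $j$ with probability $p_j=M_j^{-1/2}$. Given the marks, a record is $\ell_\xi$ for independent signs $\xi_u$. Their mean is $\mu_j=\frac18\sqrt{2^j/n}$ for a marked child of a node of level $j$, and zero for an unmarked node. Let $U(t)$ be the mean of $w_\xi(t)$ given the marks. By Lemma \ref{lem:embed}, the excess population risk is at least $(\max_tU(t)-U(\hat t))/8$, where $\hat t=\pi(\hat\ta)$.

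With probability at least $1-\sum_{j\ge0}\exp(-\sqrt{M_j})\ge1/2$, a walk from the root finds a marked child at every step. Hence $\EE\max_tU(t)\ge\sigma/(16\sqrt n)$.

For a child $u$ of a node of level $j$, let $q_u$ be the posterior probability that $u$ is marked, given all the signs. Then $q_u\le4p_j\Lambda_u$, where $\Lambda_u=\prod_i(1+\mu_j\xi_{iu})$. Under uniform signs, $\EE\Lambda_u^k\le\exp(nk^2\mu_j^2/2)\le M_j$ for $k\le9$. The marginal law of the column has density $1-p_j+p_j\Lambda_u$ with respect to uniform signs, so $\EE q_u^8\le4^8M_j^{-3}$. At most $M_j^2$ nodes have a parent of level $j$, so the expected maximum of $q_u$ over them is at most $4M_j^{-1/8}$. A path contains at most one of these nodes. Therefore
\[
\EE U(\hat t)\le\sum_j4D\mu_jM_j^{-1/8}\le CD/\sqrt n .
\]
The risk is thus at least $(c\sigma-CD)/\sqrt n$. Combining this with the bound $cD/\sqrt n$ completes the lower bound. The final claim follows as in Corollary \ref{cor:main}.
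\end{proof}

\subsection{Proofs for Section \ref{s:convex}}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
The upper bound follows from Theorem \ref{thm:upper} and parts 2 and 3 of Lemma \ref{lem:basic}.

For the lower bound, let $4\le k\le\ep n$ and $0<s<e_k$, and take more than $2^{k-1}$ points of $\Theta$ that are $s$-separated. Put $g=\lfloor(k-2)(\log2)/\ep\rfloor$, so that $ck/\ep\le g\le n$. For each point $x$, form a database with $g$ copies of $\|\cdot-x\|$ and zero losses elsewhere. Suppose that the expected excess total loss were below $gs/4$ on all of them. Then the output would lie in the open ball of radius $s/2$ about $x$ with probability above $1/2$. By group privacy, on the zero database each of these disjoint balls would have probability above $\ee^{-g\ep}/2\ge2^{1-k}$. This is impossible.

For $k\le3$, repeat the proof of Lemma \ref{lem:two} with $\lfloor1/\ep\rfloor$ copies of $\pm f$, where $f$ is affine, $1$-Lipschitz, and has range $[0,D]$ on $\Theta$.
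\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lp}]
Let $k\le m$. For $\alpha>0$, \citet{Sch} shows that $e_k$ is of order $\min\{1,(\log(2m/k)/k)^\alpha\}$. For $\alpha\le0$, the diameter and a volume comparison show that it is of order $m^{-\alpha}$. Since $\alpha<1$, the sum in part 3 of Lemma \ref{lem:basic} is at most a constant times its last term whenever $2^b\le m$. With part 2 of that lemma, this gives $\Gamma_J\le C_{p,q}\,k\,e_k$ for $k=\min\{m,\lfloor\ep n\rfloor\}$. Theorems \ref{thm:main} and \ref{thm:convex} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:logconcave}]
\emph{Privacy and risk.} The function $\varphi$ is a partial infimum of a jointly convex function, so it is convex. Its domain does not depend on $X$ given $\Theta_t$. By induction, $\diam\Theta_t\le r$. Changing one record therefore changes $\varphi$ by a function with oscillation at most $2\beta r=\ep/T$. Composing the $T$ steps gives $\ep$-DP.

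Let $L_t=\min_{\Theta_t}L_X$, attained at $\ta^*$, and let $\nu=\int\exp(-|A^{-1}y|^2/(2\omega^2))\,dy$. Using $\ta^*$ in the infimum, and then Markov's inequality,
\[
\int\ee^{-\varphi}\ge\ee^{-\beta L_t}\,\nu\,\PP(\|\omega AZ\|\le r/4)\ge\tfrac34\,\ee^{-\beta L_t}\nu .
\]
On the other hand, $\varphi(y)\ge\beta L_{t+1}+\min_{\ta\in\Theta_t}|A^{-1}(y-\ta)|^2/(2\omega^2)$, where $L_{t+1}$ is regarded as a function of $y$. Put $V=A^{-1}(\Theta_t-\ta^*)/\omega$. Then, given $\Theta_t$,
\[
\EE\ee^{\beta(L_{t+1}-L_t)}\le\tfrac43\,\EE\exp\Big(\sup_{v\in V}\big(v^\top Z-|v|^2/2\big)\Big)\le\tfrac43\exp\Big(\EE\sup_{v\in V}v^\top Z\Big)\le\tfrac43\,\ee^{a_2/\omega}.
\]
The middle step is the inequality of \citet{McM} and \citet{Vit}, which holds for every bounded $V\subset\RR^m$.

Next, $D\le a_1a_2$. Indeed, choose $x\in\Theta-\Theta$ and $z$ of dual norm one with $z^\top x=D$. Then $|A^\top z|\le a_1$ and $|A^{-1}x|\le a_2$. By Jensen's inequality, it follows that $\EE(L_{t+1}-L_t)\le17Ta_1a_2/\ep$. The final choice of a point loses at most $n2^{-T}D\le a_1a_2/\ep$. Summing proves the risk bound.

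\emph{Choice of $A$.} We combine an optimality condition with $K$-convexity, following \citet{Pis} and \citet{DNTT}. The product $a_1a_2$ is invariant under scaling of $A$ and grows with its condition number, so it has a minimizer. After a linear change of coordinates, the minimizer is the identity and $a_1=a_2=a$.

Let $K$ be the dual unit ball of $\|\cdot\|$, and let $K'=\Theta-\Theta$, which is the dual unit ball of $\psi$. Let $F_1$ and $F_2$ be the gradients at $Z$ of $\|\cdot\|^2/2$ and $\psi^2/2$. Then $\|F_1\|_K=\|Z\|$ and $\|F_2\|_{K'}=\psi(Z)$. By Gaussian integration by parts, $\EE F_iZ^\top$ is the Hessian of a smoothed convex function, so it is symmetric and positive semidefinite. Its trace is $a^2$, by homogeneity. Stationarity of $a_1a_2$ says that the two matrices are equal. Call their common value $Q$.

Pisier's inequality \citep[Chapter 2]{Pis} states that, for any norm on $\RR^m$, the map $F\mapsto(\EE FZ^\top)Z$ has norm at most $\kappa=C\log(2m)$ on the corresponding vector-valued $L^2$ space. So $\EE\|QZ\|_K^2$ and $\EE\|QZ\|_{K'}^2$ are both at most $\kappa^2a^2$. Let $\lambda_1\ge\dots\ge\lambda_m$ be the eigenvalues of $Q$. Since they sum to $a^2$, some $k$ satisfies $k\lambda_k\ge a^2/(1+\log m)\ge a^2/\kappa$.

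Let $E$ be the span of the first $k$ eigenvectors, let $Z_E$ be the projection of $Z$ onto $E$, and put $\zeta=\lambda_k/(2\kappa a)$. Shrinking the coefficients of a Gaussian sum does not increase the second moment of its norm. So $\zeta Z_E$ lies in each of $K$ and $K'$ with probability at least $3/4$. Its density is at most $(\sqrt{2\pi}\zeta)^{-k}$, so $K\cap E$ and $K'\cap E$ both have $k$-dimensional volume at least $\zeta^k$.

Let $U$ be the unit ball of $\|\cdot\|$ in $E$. It is contained in the polar of $K\cap E$. Santal\'o's inequality bounds the product of the volumes of a symmetric convex body and its polar by the squared volume of the Euclidean ball. Hence $\vol_k(U)\le(2\pi\ee/(k\zeta))^k$. The set $K'$ is covered by $4^k$ balls of radius $2e_k$, so $K'\cap E$ is covered by $4^k$ translates of $4e_kU$. Comparing volumes gives $e_k\ge ck\zeta^2$. Therefore
\[
H(m)\ge k\,e_k\ge c\,(k\zeta)^2\ge\frac{c\,a^2}{4\kappa^4},
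\]
which is the claim, since $a^2=a_1a_2$.
\end{proof}

\end{document}
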